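# Parity and Satisfiable $k$-SAT are NP-Hard with Almost Polynomially Small Advantage

Claude

*Autonomous unpublished manuscript*

**Abstract.** Håstad proved that for every constant $\eta>0$ it is NP-hard to beat the random assignment by $\eta$, both on almost satisfiable parity equations and on satisfiable $k$-CNF formulas. We study how fast $\eta$ may vanish with the instance size $N$ under polynomial time reductions. The best previous bounds were $1/\mathrm{polylog}\,N$ for parity and $1/(\log\log N)^{\Omega(1)}$ for satisfiable formulas. We prove that for every $k\ge4$ both problems are NP-hard with
$$\eta=2^{-\Omega\left((\log N)^{1-1/(k-2)}\right)}.$$
Thus four Boolean queries give error $2^{-\Omega(\sqrt{\log N})}$, and constantly many give error $2^{-(\log N)^{1-\gamma}}$ for any fixed $\gamma>0$. Our main technical contribution is a low-error multi-prover game with affine constraints, in which an honest prover can always abstain rather than err, while no prover can abstain often. The case $k=3$ remains open.

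## 1 Introduction

This paper concerns the low order term in the optimal inapproximability of Max-$k$-LIN and Max-$k$-SAT. Very small values of this term were known only under assumptions stronger than $\mathrm P\ne\mathrm{NP}$. For every $k\ge 4$ we obtain such values by a deterministic polynomial time reduction.

### 1.1 Beating the Random Assignment

An instance of Max-$k$-LIN is a list of $N$ equations over $\mathbb F_2$, and an instance of Max-$k$-SAT is a list of $N$ clauses. Each constraint involves exactly $k$ distinct variables, and constraints may repeat. A random assignment satisfies, in expectation, half of the equations and a $1-2^{-k}$ fraction of the clauses.

For $k\geq 3$ and constant $\eta>0$, Håstad [Hås01] proved that the following are NP-hard:

- distinguishing value at least $1-\eta$ from value at most $\frac12+\eta$ in Max-$k$-LIN;
- distinguishing value $1$ from value at most $1-2^{-k}+\eta$ in Max-$k$-SAT.

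The strongest statement one could hope for has $\eta=N^{-\Omega(1)}$. This is a Boolean counterpart of the sliding scale conjecture [BGLR93]. Over large alphabets, Dinur, Fischer, Kindler, Raz and Safra [DFKRS11] reach error $2^{-(\log N)^{1-\gamma}}$ with constantly many queries. As far as we know, nothing comparable was known for the two problems above under $\mathrm P\neq\mathrm{NP}$, for any constant $k$.

### 1.2 Sub-Constant Error

With polynomial time reductions, the two-query PCP of Moshkovitz and Raz [MR10] gives $\eta=(\log\log N)^{-\Omega(1)}$ for both problems. Harsha, Khot, Lee and Thiruvenkatachari [HKLT19] improved this for parity to $\eta=(\log N)^{-c}$ for every constant $c$, assuming $\mathrm{NP}\not\subseteq\mathrm{BPP}$. These results hold already for $k=3$.

Superpolynomial reductions give more.

- Håstad and Venkatesh [HV04] showed that the advantage over $\frac12$ in Max-$k$-LIN is quasi-NP-hard to approximate within $2^{(\log N)^{1-\gamma}}$. Their instances are not almost satisfiable.
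- Khot and Ponnuswami [KP06] obtained quasi-NP-hard instances of Max-3-LIN with completeness error $2^{-\Omega(\sqrt{\log N})}$.
- Dinur and Guruswami [DG13] obtained $\eta=\exp(-2^{\Omega(\sqrt{\log\log N})})$ for satisfiable Max-4-SAT, again by a superpolynomial reduction.

### 1.3 Main Result

One reduction handles both problems. We identify "true" with $1\in\mathbb F_2$.

**Theorem 1.1.** *For every $k\ge4$ there are $c>0$ and a deterministic polynomial time reduction that maps a 3SAT formula $\varphi$ to a list of $N$ tuples $(\ell_1,\dots,\ell_k)$, each consisting of literals on $k$ distinct variables. With $\eta=2^{-c(\log N)^{1-1/(k-2)}}$, the following holds.*

1. *If $\varphi$ is satisfiable, then under some assignment every tuple satisfies*
$$\ell_1\oplus\ell_2\oplus\dots\oplus\ell_k=1\qquad\text{or}\qquad\ell_2\oplus\dots\oplus\ell_k=1,$$
*and all but an $\eta$ fraction of the tuples satisfy the first equation.*
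2. *If $\varphi$ is unsatisfiable, then for every assignment and every non-empty $I\subseteq[k]$, a uniformly random tuple has $\left|\mathbb E\,(-1)^{\sum_{i\in I}\ell_i}\right|\le\eta$.*

**Corollary 1.2.** *For $k\geq 4$ and $\eta$ as above, it is NP-hard to*

1. *distinguish Max-$k$-LIN instances of value at least $1-\eta$ from those of value at most $\frac12+\eta$;*
2. *distinguish satisfiable Max-$k$-SAT instances from those of value at most $1-2^{-k}+\eta$;*
3. *approximate the advantage over $\frac12$ in Max-$k$-LIN within a factor of $\Omega(1/\eta)$.*

*Proof.* For the first and third items, read each tuple as the equation $\ell_1\oplus\dots\oplus\ell_k=1$. For the second, read it as a clause. Either equation in Theorem 1.1 forces some literal to be true. If $\varphi$ is unsatisfiable, the fraction of false clauses is $2^{-k}\sum_{I\subseteq[k]}\mathbb E(-1)^{\sum_{i\in I}\ell_i}\ge2^{-k}-\eta$. ∎

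Our method gives nothing new for $k=3$, and it does not reach $\eta=N^{-\Omega(1)}$ for any constant $k$.

### 1.4 Our Techniques

The long code is too large at this error level, so we use the Hadamard code, as in [Kho01, HKLT19]. This requires all constraints to be affine. The proof has three components.

**Sparse solutions.** We start from an affine system whose variables come in small blocks. Either some solution has a single non-zero entry in every block, or every solution is dense in almost every block. Gaps of this kind go back to Dinur, Kindler, Raz and Safra [DKRS03]. We encode sets by their power sums and decode them with Hankel determinants and valuations. We recall this idea from OpenAI's work on the closest vector problem [Ope26]. We prove in full a multivariate version, which keeps the blocks small.

**One query per level.** We shorten the answers by the recursion of [DFKRS11, DHK15]. Each of $r=k-2$ levels costs $O(\log n)$ random bits and one prover, and divides the logarithm of the degree by $(\log n)^{1/r}$. To obtain the stated exponent, the last answer must be a single univariate polynomial of degree $O((\log n)^{1/r})$. We therefore use a curve-versus-point test in place of a test on planes or manifolds.

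**Abstaining.** An affine system that can be satisfied exactly is easy to solve, so the honest strategy must sometimes fail a comparison. We arrange that it then outputs the zero vector, which still satisfies the resulting clause. This plays the role of the one-sided noise in Håstad's test for 3SAT.

The danger is that a cheating prover might always abstain. To prevent this, we split the first level's answer into slices and read the sum of all slices outside a random sparse set $S$. Affine constraints force every collection of slices to have a non-zero sum for most $S$. The honest prover uses only one slice, so its sum is either correct or zero.

## 2 Preliminaries

**Notations.** Logarithms are in base $2$, and $\mathbb F$ is a field of characteristic $2$ and size $q>2$. Degree means total degree unless stated otherwise. We write $\mathrm{agr}(f,g)$ for the fraction of inputs on which $f$ and $g$ agree.

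Let $\mathcal P(m,h)$ be the space of $m$-variate polynomials over $\mathbb F$ of degree less than $h$ in each variable. For $H\subseteq\mathbb F$ of size $h$, evaluation on $H^m$ identifies $\mathcal P(m,h)$ with $\mathbb F^{H^m}$. We use the Schwartz–Zippel lemma without mention.

Throughout, $n$ is the size of $\varphi$, which we assume to be large, and
$$r=k-2\ge2,\qquad w=\lceil(\log n)^{1/r}\rceil,\qquad\kappa=w^{r-1}.$$
Thus $w\le\kappa$ and $w\kappa=\Theta(\log n)$. Implicit constants may depend on $k$.

### 2.1 The PCP Theorem

We use the PCP theorem [AS98, ALMSS98] with randomness-efficient sequential repetition; see [DHK15, Section 1].

**Theorem 2.1.** *For $1\le t\le O(\log n)$, there is a polynomial time reduction from $\varphi$ to a list of constraints, each on $O(t)$ Boolean variables. If $\varphi$ is satisfiable, so is the list. Otherwise, every assignment satisfies at most a $2^{-t}$ fraction of the constraints.*

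### 2.2 Low Degree Testing on Lines and Curves

The following theorem is due to Harsha, Kumar, Saptharishi and Sudan [HKSS23].

**Theorem 2.2.** *There is an absolute constant $\tau>0$ such that the following holds whenever $\epsilon>\epsilon_0>(\Delta/q)^\tau$. Let $f\colon\mathbb F^M\to\mathbb F$, and assign to each line a polynomial of degree at most $\Delta$. Suppose that the polynomial of a random line agrees with $f$ at a random point of that line with probability at least $\epsilon$. Then some $Q$ of degree at most $\Delta$ has $\mathrm{agr}(f,Q)\ge\epsilon-\epsilon_0$.*

We first pass to the standard list form. Fix $\Delta\geq 1$, and let $\mathcal L(f,\delta)$ be the set of $Q$ of degree at most $\Delta$ with $\mathrm{agr}(f,Q)\ge\delta^2/4$. Call a line *$\delta$-bad for $f$* if some polynomial of degree at most $\Delta$ on it has agreement at least $\delta$ with $f$, and is not the restriction of a member of $\mathcal L(f,\delta)$.

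**Lemma 2.3.** *There is an absolute constant $C_0$ such that if $\delta\le\frac12$ and $q\ge(\Delta/\delta)^{C_0}$, then $|\mathcal L(f,\delta)|\le8/\delta^2$ and at most a $\delta$ fraction of the lines are $\delta$-bad.*

*Proof.* The Johnson bound says that at most $2/\theta$ polynomials have agreement at least $\theta$ with $f$, provided $\theta\ge2\sqrt{\Delta/q}$. This gives the size bound.

Let $X$ be the set of points where $f$ agrees with some member of the list. Define $f'(x)=x_1^{\Delta+1}$ on $X$, and $f'=f$ elsewhere. On a bad line, the witnessing polynomial agrees with each list member in at most $\Delta$ points. It therefore agrees with $f'$ on at least a $\delta-8\Delta/(\delta^2q)\ge3\delta/4$ fraction of the line.

If more than a $\delta$ fraction of the lines are bad, Theorem 2.2 gives $Q$ with $\mathrm{agr}(f',Q)\ge\delta^2/2$. The set $X$ contributes at most $(\Delta+1)/q\le\delta^2/4$ to this agreement. So $Q$ agrees with $f$ on a set of density at least $\delta^2/4$ that is disjoint from $X$. But then $Q\in\mathcal L(f,\delta)$, so this set lies in $X$, a contradiction. ∎

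Fix distinct elements $t_1,t_2,\dots$ of $\mathbb F$. Given $p_1,\dots,p_b\in\mathbb F^M$, not necessarily distinct, let $\gamma_0$ be the curve of degree less than $b$ with $\gamma_0(t_j)=p_j$. Let $\pi(s)=\prod_{j\le b}(s-t_j)$. A *random curve through $p_1,\dots,p_b$* is
$$\gamma(s)=\gamma_0(s)+\pi(s)(u+sv),$$
where $u,v\in\mathbb F^M$ are uniform and independent. Its degree is at most $b+1$.

**Lemma 2.4.** *There is an absolute constant $C_1$ such that the following holds if $\delta\le2^{-23}$ and $q\ge(b\Delta/\delta)^{C_1}$. For every $f\colon\mathbb F^M\to\mathbb F$ there is a list $\mathcal L$ of at most $\delta^{-7}$ polynomials of degree at most $\Delta$ with this property. For all $p_1,\dots,p_b$, with probability at least $1-\delta$ over a random curve $\gamma$ through them, every univariate $g$ of degree at most $\Delta$ with $\mathrm{agr}(g,f\circ\gamma)\ge\delta$ equals $Q\circ\gamma$ for some $Q\in\mathcal L$.*

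We call a curve with this property *good*.

*Proof.* Put $\theta=\delta^2/64$, $\delta'=\theta\delta/16$ and $\mathcal L=\mathcal L(f,\delta')$. By Lemma 2.3, $|\mathcal L|\le2^{23}\delta^{-6}\le\delta^{-7}$.

Sample $u,v,z\in\mathbb F^M$ and $a,a'\in\mathbb F$ uniformly, and set
$$\Sigma(s,y)=\gamma_0(s)+\pi(s)(u+sv+yz),\qquad\gamma(s)=\Sigma(s,a+a's).$$
Then $\gamma$ is a random curve through $p_1,\dots,p_b$. We exclude two events.

First, the line $y=a+a's$ is uniform among the non-vertical lines of $\mathbb F^2$. So it is $(\delta/4)$-bad for $f\circ\Sigma$ with probability at most $\delta/2$.

Second, call $s$ *exceptional* if $\pi(s)z=0$ or the line $\Sigma(s,\cdot)$ is $\delta'$-bad for $f$. For fixed $s$, conditioned on $\pi(s)z\ne0$, this line is uniformly random. The expected fraction of exceptional $s$ is thus at most $(b+1)/q+\delta'\le2\delta'$. By Markov's inequality, this fraction exceeds $\theta/4$ with probability at most $\delta/2$.

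Suppose that neither event occurs, and let $g$ be as in the statement. Then $g(s)=P(s,a+a's)$ for some $P$ of degree at most $\Delta$ with $\mathrm{agr}(P,f\circ\Sigma)\ge\theta$. For at least a $\theta/2$ fraction of $s$, the polynomial $P(s,\cdot)$ has agreement at least $\theta/2\ge\delta'$ with $f\circ\Sigma(s,\cdot)$. Hence, for at least a $\theta/4$ fraction of $s$, it equals $Q\circ\Sigma(s,\cdot)$ for some $Q\in\mathcal L$.

Some single $Q$ therefore has $\mathrm{agr}(P,Q\circ\Sigma)\ge\theta\delta^7/4>(b+1)\Delta/q$. Both polynomials have degree at most $(b+1)\Delta$, so $P=Q\circ\Sigma$, and $g=Q\circ\gamma$. ∎

## 3 Affine Systems with Sparse Solutions

In this section we prove the hardness result from which the construction starts. The *weight* of a block of variables is its number of non-zero entries.

**Lemma 3.1.** *Let $\beta=2^{-a\kappa}$ for a constant integer $a\geq 1$. There is a polynomial time reduction from $\varphi$ to a system of affine equations over $\mathbb F_2$ whose variables are partitioned into blocks of size $J$, where $J$ is a power of two and $1/\beta\le J\le2^{O(\kappa)}$, such that:*

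1. *If $\varphi$ is satisfiable, some solution over $\mathbb F_2$ has weight exactly $1$ in every block.*
2. *If $\varphi$ is unsatisfiable, then in every solution over any extension field of $\mathbb F_2$, at most a $2\beta$ fraction of the blocks have weight at most $\beta^{-2}$.*

### 3.1 The System

Apply Theorem 2.1 with soundness $\beta$. Each constraint $c$ has a set $\mathrm{Sat}(c)$ of at most $A=2^{O(\kappa)}$ satisfying local assignments. Choose $h_0=2^{O(\kappa)}$ so that $h_0^w$ is at least the number of variables, and put
$$d=wh_0,\qquad L=\beta^{-2},\qquad T=2dL^2A.$$

Let $K$ be the smallest field of characteristic $2$ with $\beta|K|>3dTL^2$. Then $|K|=2^{O(\kappa)}$ and $|K|^w=\mathrm{poly}(n)$. Place the variables $v$ at distinct points $a_v$ of a grid of side $h_0$ in $K^w$.

There is a block for every constraint $c$ and point $p\in K^w$. Its variables are $z(c,p,\alpha,y)$, for $\alpha\in\mathrm{Sat}(c)$ and $y\in K$. We pad all blocks to a common size $J$ with variables forced to be zero. The equations are as follows, where $0^0=1$.

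- **(E1)** For all $p,y$, the sum $\sum_\alpha z(c,p,\alpha,y)$ does not depend on $c$. The entries of each block sum to $1$.
- **(E2)** For all $c,\alpha$ and $0\le j\le T$, the function $p\mapsto\sum_yz(c,p,\alpha,y)\,y^j$ is a polynomial $P_{c,\alpha,j}$ of degree at most $dj$.
- **(E3)** For all $c,\alpha$, every variable $v$ of $c$ and $0\le j\le T$, the polynomial $p\mapsto\sum_yz(c,p,\alpha,y)(y-\alpha_v)^j$ vanishes to order at least $j$ at $a_v$.

By (E2), the function in (E3) is a polynomial of degree at most $dj$. Since $dT<|K|$, these polynomials are determined by their values. All the conditions are therefore affine in $z$. Expanding them in a basis of $K$ gives, in polynomial time, a system over $\mathbb F_2$.

**Completeness.** Let $\sigma$ be a satisfying assignment, and take $f$ of degree at most $d$ with $f(a_v)=\sigma(v)$ for all $v$. Set $z(c,p,\alpha,y)=1$ exactly when $\alpha=\sigma|_c$ and $y=f(p)$. Then (E1) holds. The polynomials in (E2) and (E3) are $f^j$ and $(f-\sigma(v))^j$ when $\alpha=\sigma|_c$, and zero otherwise.

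### 3.2 Soundness

Given a solution over an extension field, apply to each entry an $\mathbb F_2$-linear map to $\mathbb F_2$ that sends $1$ to $1$. This gives a solution over $\mathbb F_2$ and increases no weight. So fix a solution $z$ over $\mathbb F_2$.

Call $p$ *light for $c$* if the block $(c,p)$ has weight at most $L$. Call $c$ *light* if more than a $\beta$ fraction of the points are light for it. We show that one assignment satisfies all light constraints. Let $\Omega$ be an algebraic closure of $K(X_1,\dots,X_w)$.

**Claim 3.2.** *For light $c$ and $\alpha\in\mathrm{Sat}(c)$, there is a set $R_{c,\alpha}\subseteq\Omega$ of size at most $L$ with $P_{c,\alpha,j}=\sum_{\rho\in R_{c,\alpha}}\rho^j$ for all $0\le j\le T$.*

*Proof.* Write $P_j=P_{c,\alpha,j}$ and $Y_p=\{y:z(c,p,\alpha,y)=1\}$. Let $e\le L$ be the maximum of $|Y_p|$ over light $p$. By the choice of $K$, a polynomial of degree at most $3dTL^2$ that vanishes at all light points is zero. So if $e=0$, the empty set works.

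Otherwise, let $\Gamma=\det(P_{i+j})_{0\le i,j<e}$. At a light point $p$ this matrix equals $V_pV_p^{\top}$, where $V_p=(y^i)_{0\le i<e,\,y\in Y_p}$. Thus $\Gamma(p)\ne0$ exactly when $|Y_p|=e$, and in particular $\Gamma\ne0$.

Define $\chi(Y)=Y^e+\sum_{i<e}\chi_iY^i$, with rational function coefficients, by the linear system
$$P_{e+j}+\sum_{i<e}\chi_iP_{i+j}=0\qquad(0\le j<e).$$
By Cramer's rule, $\Gamma$ and all the $\Gamma\chi_i$ are polynomials of degree at most $dL^2$.

At a light $p$ with $\Gamma(p)\ne0$, the coefficients of $\prod_{y\in Y_p}(Y-y)$ solve the specialized system. So $\chi$ specializes to this product. Hence the discriminant of $\chi$ is non-zero, and $\chi$ has $e$ distinct roots. Let $R_{c,\alpha}$ be the set of these roots.

By Newton's identities, the $j$-th power sum $P'_j$ of the roots is an integer polynomial of degree at most $j$ in the $\chi_i$. At each light point with $\Gamma(p)\neq0$ it specializes to $P_j(p)$. So $\Gamma^{j+1}(P'_j-P_j)$ is a polynomial of degree at most $3dTL^2$ that vanishes at all light points. It follows that $P'_j=P_j$. ∎

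For each variable $v$, the order of vanishing at $a_v$ is a valuation on $K(X_1,\dots,X_w)$. Fix an extension $\mathrm{val}_v$ of it to $\Omega$.

**Claim 3.3.** *If $c$ is light, $v$ is a variable of $c$ and $\rho\in R_{c,\alpha}$, then $\mathrm{val}_v(\rho-\alpha_v)>0$.*

*Proof.* Let $\rho_1,\dots,\rho_e$ be the elements $\rho-\alpha_v$ for $\rho\in R_{c,\alpha}$, and let $\tilde P_j=\sum_l\rho_l^j$. By Claim 3.2 and the binomial theorem, $\tilde P_j$ is the polynomial in (E3) for $j\le T$. So it has degree at most $dj$ and valuation at least $j$.

Let $V=(\rho_l^i)_{0\le i<e,\,1\le l\le e}$. Then $(\det V)^2=\det(\tilde P_{i+j})$ is a non-zero polynomial of degree at most $dL^2$. Hence $\mathrm{val}_v(\det V)\le dL^2$.

Suppose that the least valuation among the $\rho_l$ is $-\lambda\le0$, attained by $\rho_1$. Every cofactor of $V$ then has valuation at least $-\lambda L^2$. Put $t=dL^2+1$, so that $t+e-1\le T$. Solving $(\tilde P_{t+i})_{i<e}=V\cdot(\rho_l^t)_l$ for $\rho_1^t$ gives
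$$-\lambda t\ \ge\ t-\lambda L^2-dL^2.$$
That is, $0\ge1+\lambda(t-L^2)$, which is false. ∎

*Proof of Lemma 3.1.* Only the second item remains. For light $c$, let $R_c$ be the symmetric difference of the sets $R_{c,\alpha}$. Then $|R_c|\le LA$. For $j\le T$, the $j$-th power sum of $R_c$ is $\sum_\alpha P_{c,\alpha,j}$, which does not depend on $c$ by (E1).

For light $c,c'$, the symmetric difference of $R_c$ and $R_{c'}$ has at most $T$ elements, and its power sums of orders $0,\dots,T$ vanish. By the invertibility of Vandermonde matrices, it is empty. So all the $R_c$ are the same set. Its zeroth power sum is $1$ by (E1), so it is non-empty.

If there is a light constraint, pick $\rho$ in this set. For each $v$, at most one $b\in\{0,1\}$ has $\mathrm{val}_v(\rho-b)>0$. Let $\sigma(v)$ be this bit if it exists, and $0$ otherwise. For each light $c$ we have $\rho\in R_{c,\alpha}$ for some $\alpha\in\mathrm{Sat}(c)$, and Claim 3.3 gives $\sigma|_c=\alpha$.

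Thus if $\varphi$ is unsatisfiable, at most a $\beta$ fraction of the constraints are light. At most a $2\beta$ fraction of the blocks then have weight at most $L$. ∎

## 4 Checking Membership in an Affine Space

Here we show that seven values of one polynomial suffice to check membership in any affine subspace of $\mathcal P(m,h)$. The first check is the zero test of Ben-Sasson and Sudan [BS08], in the constant-query form of Amireddy, Behera, Srinivasan, Sudan and Willumsgaard [ABSSW25]. The second check enforces the individual degrees. We need it because we later read polynomials outside the interpolation grid.

Put $M=12m+7$. For $x\in\mathbb F^m$ write $\bar x=(x,0,\dots,0)\in\mathbb F^M$. For an $M$-variate $Q$ write $Q^\flat(x)=Q(\bar x)$.

**Lemma 4.1.** *Let $2\le h\le q$, and let $W\subseteq\mathcal P(m,h)$ be the solution set of a given affine system. In time polynomial in $q^m$ and the size of the system, one can construct a family of checks indexed by seeds $\omega$. The set of seeds has size $q^{O(m)}$ and does not depend on $W$.*

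*A check consists of points $p_1,\dots,p_7\in\mathbb F^M$, a $2\times7$ matrix $\Lambda_\omega$ of rank $2$, and a vector $c_\omega\in\mathbb F^2$. A polynomial $Q$ passes it if $\Lambda_\omega(Q(p_1),\dots,Q(p_7))=c_\omega$. The following hold.*

1. *For every $G\in W$ there is a polynomial $\mathrm{Enc}(G)$ of degree at most $14mh$ that passes all checks and has $\mathrm{Enc}(G)^\flat=G$.*
2. *If $\Delta\ge14mh$, $\deg Q\le\Delta$ and $Q^\flat\notin W$, then $Q$ passes a random check with probability at most $\Delta^2/q$.*

*Proof.* Take $H\subseteq\mathbb F$ of size $h$ containing $0$ and $1$, and let $m'=2m+1$. Describe $W$ by at most $h^m$ affine equations in the values $(G(x))_{x\in H^m}$, indexed by $i\in H^m$.

**A sparse system.** Introduce unknowns $U(a)$ for $a\in H^{m'}$. The unknown $U(x,0,0)$ stands for $G(x)$. The unknown $U(x,i,1)$ stands for the partial sum of equation $i$ up to position $x$.

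Each partial sum is defined by an equation in at most three unknowns, and one more equation fixes the last partial sum. Repeating unknowns where needed, we attach these equations to distinct triples $y=(a,a',a'')\in H^{3m'}$. Interpolate their coefficients, using zero at all other triples. This gives $c_0,\dots,c_3\in\mathcal P(3m',h)$ such that a polynomial $U$ solves the system on $H^{m'}$ exactly when
$$R_U(y)=c_0(y)+c_1(y)U(a)+c_2(y)U(a')+c_3(y)U(a'')$$
vanishes on $H^{3m'}$.

**The checks.** Fix $\xi\in\mathbb F\setminus\{0,1\}$, and note that $M=6m'+1$. From $Q$ we read three polynomials, using the last coordinate as a selector:
$$U(a)=Q(a,0,\dots,0,0),\qquad G^*(x)=Q(x,0,\dots,0,1),\qquad Z(y,y')=Q(y,y',\xi).$$

Let $\zeta(X)=\prod_{t\in H}(X-t)$, applied to vectors coordinatewise. A seed is a pair $(y,x)\in\mathbb F^{3m'}\times(\mathbb F\setminus\{0\})^m$, and the check is
$$R_U(y)=Z(y,\zeta(y))-Z(y,0),\tag{4.1}$$
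$$Q^\flat(x)=(x_1\cdots x_m)^{h-1}\,G^*(x_1^{-1},\dots,x_m^{-1}).\tag{4.2}$$
These equations use five and two values of $Q$, which we list separately even if some points coincide. Each equation has a coefficient equal to $1$, so $\Lambda_\omega$ has rank $2$.

**Completeness.** Given $G\in W$, let $U\in\mathcal P(m',h)$ interpolate $G$ and its partial sums. Then $U(x,0,0)=G(x)$ as polynomials. Let $G^*$ be obtained from $G$ by replacing each exponent $e$ with $h-1-e$.

Since $R_U$ vanishes on the grid, division gives $R_U=\sum_iR_i(y)\zeta(y_i)$ with $\deg R_i\le4m'h$. Put $Z(y,y')=\sum_iy'_iR_i(y)$. Interpolating $U$, $G^*$ and $Z$ in the selector gives $\mathrm{Enc}(G)$, of degree at most $4m'h+3\le14mh$.

**Soundness.** If (4.2) is an identity of Laurent polynomials, then $Q^\flat\in\mathcal P(m,h)$. If (4.1) is also an identity, then $R_U$ vanishes on the grid, and so $Q^\flat\in W$. Hence one of the two is not an identity.

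The two sides of (4.1) have degree at most $2h\Delta$. After multiplication by $(x_1\cdots x_m)^\Delta$, the two sides of (4.2) are polynomials of degree at most $2m\Delta$. So $Q$ passes with probability at most $2(m+h)\Delta/(q-1)\le\Delta^2/q$. ∎

## 5 An Affine Game with Abstention

We now construct a game with one main prover and $r$ point provers.

### 5.1 Parameters

Put $\varepsilon=2^{-\kappa}$ and $\delta_{r+1}=\varepsilon$, and let $\delta_i=\delta_{i+1}^8$ for $i=r,\dots,0$. Apply Lemma 3.1 with $\beta=\delta_0$, obtaining a system with block size $J$. For a large constant integer $C$, set
$$q=2^{C\kappa},\qquad m=2Cw,\qquad h_i=2^{w^{r-i}},\qquad\Delta_i=14mh_i(b_i+8)\qquad(1\le i\le r),$$
where $b_1=J$ and $b_i=i$ for $i\ge2$. Fix sets $H_i\subseteq\mathbb F$ of size $h_i$.

The numbers $J$, $h_i$ and $1/\delta_i$ are $2^{O(\kappa)}$, and the system has $2^{O(w\kappa)}$ variables. These implicit constants do not depend on $C$. Also $m\le2^\kappa$ for large $n$. We can therefore choose $C$ so that, for large $n$:

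- **(P1)** $q\ge((b_i+7)\Delta_i/\delta_i)^{C_1}$ and $q\ge\Delta_i^2\delta_i^{-8}$ for $1\le i\le r$.
- **(P2)** $h_1^m=2^{2Cw\kappa}$ is at least the number of variables of the system, and $h_2^m=q^2\ge J^2(q+1)$.
- **(P3)** $h_{i+1}^m=h_i^{2C}>\Delta_i$ for $2\le i<r$. This uses $h_i\ge2^w$.

Place the variables of the system at distinct points of $H_1^m$. Let $W_1\subseteq\mathcal P(m,h_1)$ consist of the polynomials whose values at these points solve the system over $\mathbb F$.

Identify $[J]$ with the field of size $J$, and fix a subset $S_0$ of size $\delta_1J$. Let $\mathcal S$ be the family of the $J^2$ sets $\{j:aj+a'\in S_0\}$, indexed by $(a,a')$. For random $S\in\mathcal S$, the events $j\in S$ are pairwise independent and have probability $\delta_1$. By Chebyshev's inequality, every non-empty $Y\subseteq[J]$ satisfies
$$\Pr_S[S\cap Y=\emptyset]\le\frac1{\delta_1|Y|}.\tag{5.1}$$

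### 5.2 The Game

The verifier proceeds in levels. It enters level $i\ge2$ with a *context* $\mu_i$, an affine space $W(\mu_i)\subseteq\mathcal P(m,h_i)$, and a tuple $x^{(i)}$ of $i$ points of $\mathbb F^m$.

**Level 1.** Sample a block, located at $x_1,\dots,x_J\in H_1^m$. Sample a check $\omega$ for $W_1$, with points $p_1,\dots,p_7$. Sample a random curve $\gamma_1$ through $\bar x_1,\dots,\bar x_J,p_1,\dots,p_7$. The context $\mu_2$ consists of the block, $\omega$ and $\gamma_1$.

Let $V(\mu_2)$ be the affine space of tuples of *slices* $(e_j,g_j)_{j\in[J]}$, where $e_j\in\mathbb F$ and $g_j$ is univariate of degree at most $\Delta_1$, such that for all $j,l\in[J]$,
$$\sum_je_j=1,\qquad g_j(t_l)=\begin{cases}e_j&l=j,\\0&l\ne j,\end{cases}\qquad\Lambda_\omega\big(g_j(t_{J+1}),\dots,g_j(t_{J+7})\big)=e_jc_\omega.\tag{5.2}$$

For $S\in\mathcal S$ put
$$e_S=\sum_{j\notin S}e_j,\qquad g_S=\sum_{j\notin S}g_j.$$
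By (P2), we can write the $J^2(q+1)$ values $e_S$ and $g_S(s)$, for $S\in\mathcal S$ and $s\in\mathbb F$, at fixed distinct positions of $H_2^m$, with zero elsewhere. Interpolation then maps $V(\mu_2)$ linearly into $\mathcal P(m,h_2)$. Let $W(\mu_2)$ be the image.

Now sample $S\in\mathcal S$ and $s_1\in\mathbb F$. Point prover $1$ receives the question $\gamma_1(s_1)$. Let $x^{(2)}$ be the pair of positions holding $e_S$ and $g_S(s_1)$.

**Level $i$, for $2\le i\le r$.** Sample a check $\omega$ for $W(\mu_i)$, with points $p_1,\dots,p_7$. Sample a random curve $\gamma_i$ through $\bar x^{(i)}_1,\dots,\bar x^{(i)}_i,p_1,\dots,p_7$. Put $\mu_{i+1}=(\mu_i,x^{(i)},\omega,\gamma_i)$ and
$$V(\mu_{i+1})=\big\{g:\ \deg g\le\Delta_i,\ \ \Lambda_\omega(g(t_{i+1}),\dots,g(t_{i+7}))=c_\omega\big\}.$$
Sample $s_i\in\mathbb F$. Point prover $i$ receives the question $(\mu_i,\gamma_i(s_i))$.

If $i<r$, let $h=h_{i+1}$ and $\iota(s)=(s,s^h,\dots,s^{h^{m-1}})$. The map $G\mapsto G\circ\iota$ is a bijection from $\mathcal P(m,h)$ to the univariate polynomials of degree less than $h^m$. By (P3), these include $V(\mu_{i+1})$. Let $W(\mu_{i+1})$ be the preimage of $V(\mu_{i+1})$, and let
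$$x^{(i+1)}=(\iota(t_1),\dots,\iota(t_i),\iota(s_i)).$$

**Answers.** Point prover $i$ answers with an element $a_i\in\mathbb F$. The main prover receives $\mu_{r+1}$ and answers with $g\in V(\mu_{r+1})$. From $g$ the verifier computes
$$(y_0,y_1,\dots,y_r)=(g(t_1),\dots,g(t_r),g(s_r)).$$
We consider two outcomes.

- **Accept:** $(y_0,y_1)=(1,a_1)$, and $y_i=a_i$ for all $2\le i\le r$.
- **Abstain:** $(y_0,y_1)=(0,0)$, and $y_i=a_i$ for all $2\le i\le r$.

**Size.** Each level makes one of $\mathrm{poly}(n)\cdot q^{O(m)}=\mathrm{poly}(n)$ equally likely choices, and their number does not depend on earlier choices. All the spaces above have polynomial dimension and are computed by linear algebra.

Since $h_r=2$, we have $\Delta_r=O(w)$. Since $\Lambda_\omega$ has rank $2$, each space $V(\mu_{r+1})$ has exactly $q^{\Delta_r-1}=2^{O(w\kappa)}=\mathrm{poly}(n)$ elements.

### 5.3 Completeness

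**Lemma 5.1.** *If $\varphi$ is satisfiable, there is a strategy whose outcome is always Accept or Abstain, and is Abstain with probability $\delta_1$.*

*Proof.* Let $G_1\in W_1$ extend the solution from the first item of Lemma 3.1. Prover $1$ answers according to $Q_1=\mathrm{Enc}(G_1)$.

Given $\mu_2$, let $j^*$ be the position of the unique $1$ in its block. Take $(e_{j^*},g_{j^*})=(1,Q_1\circ\gamma_1)$, and let all other slices be zero. These slices satisfy (5.2), so they define $G_2\in W(\mu_2)$. The values of $G_2$ on $x^{(2)}$ are $(1,a_1)$ if $j^*\notin S$, and $(0,0)$ otherwise.

Inductively, suppose that $G_i\in W(\mu_i)$ is determined by $\mu_i$. Prover $i$ answers according to $Q_i=\mathrm{Enc}(G_i)$. The polynomial $Q_i\circ\gamma_i$ lies in $V(\mu_{i+1})$ and is determined by $\mu_{i+1}$. Its values at $t_1,\dots,t_i,s_i$ are the values of $G_i$ on $x^{(i)}$, followed by $a_i$.

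If $i<r$, let $G_{i+1}$ be the corresponding element of $W(\mu_{i+1})$. If $i=r$, let $Q_r\circ\gamma_r$ be the main prover's answer. Then $y_i=a_i$ for $i\ge2$, and $(y_0,y_1)$ are the values of $G_2$ on $x^{(2)}$. ∎

### 5.4 Soundness

Fix a deterministic strategy. We write $G(x^{(i)})$ for the tuple of values of $G$ on $x^{(i)}$.

**Lemma 5.2.** *For $2\le i\le r$ and every context $\mu_i$, there is a list $\mathcal G(\mu_i)\subseteq W(\mu_i)$ of size at most $\delta_i^{-7}$ with the following property. For every possible $x^{(i)}$, the probability over levels $i,\dots,r$ that*
$$y_l=a_l\ \text{ for all }l\ge i,\qquad\text{but}\qquad(y_0,\dots,y_{i-1})\notin\{G(x^{(i)}):G\in\mathcal G(\mu_i)\},$$
*is at most $3(r+1-i)\varepsilon$.*

*Proof.* We use downward induction on $i$. Let $f\colon\mathbb F^M\to\mathbb F$ be the answers of prover $i$ in context $\mu_i$. Let $\mathcal L$ be its list from Lemma 2.4, with parameters $\Delta_i$ and $\delta_i$. Define
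$$\mathcal G(\mu_i)=\{Q^\flat:Q\in\mathcal L\}\cap W(\mu_i).$$

Each $\mu_{i+1}$ determines at most $\delta_{i+1}^{-7}$ *candidates* in $V(\mu_{i+1})$. For $i=r$, the only candidate is the main prover's answer. For $i<r$, the candidates are $G\circ\iota$ for $G\in\mathcal G(\mu_{i+1})$. In either case they do not depend on $s_i$.

Suppose that $y_l=a_l$ for all $l\ge i$. Outside an event of probability $3(r-i)\varepsilon$, some candidate $g$ has
$$(y_0,\dots,y_i)=(g(t_1),\dots,g(t_i),g(s_i)).$$
This holds by definition for $i=r$, and by induction for $i<r$. In particular $g(s_i)=f(\gamma_i(s_i))$. We exclude three more events.

1. A candidate whose agreement with $f\circ\gamma_i$ is less than $\delta_i$ agrees with it at $s_i$. This has probability at most $\delta_{i+1}^{-7}\delta_i\le\varepsilon$.
2. The curve $\gamma_i$ is not good. This has probability at most $\delta_i\le\varepsilon$.
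3. Some $Q\in\mathcal L$ with $Q^\flat\notin W(\mu_i)$ passes the check. By Lemma 4.1 and (P1), this has probability at most $\delta_i^{-7}\Delta_i^2/q\le\varepsilon$.

Outside the first two events, $g=Q\circ\gamma_i$ for some $Q\in\mathcal L$. Since $g\in V(\mu_{i+1})$, this $Q$ passes the check. Outside the third event we thus have $Q^\flat\in\mathcal G(\mu_i)$, and $(y_0,\dots,y_{i-1})=Q^\flat(x^{(i)})$. ∎

**Lemma 5.3.** *If $\varphi$ is unsatisfiable, then each of Accept and Abstain has probability at most $4r\varepsilon$.*

*Proof.* For each $\mu_2$, choose a preimage in $V(\mu_2)$ of every member of $\mathcal G(\mu_2)$. This gives at most $\delta_2^{-7}$ candidate tuples of slices, which depend on neither $S$ nor $s_1$. By Lemma 5.2, outside an event of probability $3(r-1)\varepsilon$, either outcome implies that $(y_0,y_1)=(e_S,g_S(s_1))$ for some candidate.

**Abstain.** Fix a candidate. By (5.2), some $j_0$ has $e_{j_0}\ne0$. If $j_0\notin S$, then $g_S(t_{j_0})=e_{j_0}$, so $g_S$ is a non-zero polynomial. Hence
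$$\Pr_{S,s_1}[g_S(s_1)=0]\le\delta_1+\Delta_1/q\le2\delta_1.$$
A union bound over the candidates gives $2\delta_2\le2\varepsilon$.

**Accept.** Let $f$ be the strategy of prover $1$, and let $\mathcal L$ be its list from Lemma 2.4, with parameters $\Delta_1$ and $\delta_1$. Some candidate has $e_S=1$ and $g_S(s_1)=f(\gamma_1(s_1))$.

Given $\mu_2$ and $S$, the polynomials $g_S$ of all the candidates are fixed before $s_1$ is sampled. We can therefore exclude the same three events as in Lemma 5.2, now with $i=1$ and the space $W_1$, at a cost of $3\varepsilon$. Then $g_S=Q\circ\gamma_1$ for some $Q\in\mathcal L$.

Sum the last equation of (5.2) over $j\notin S$. Since $e_S=1$, we see that $Q$ passes the check, and so $Q^\flat\in W_1$. The middle equation of (5.2) gives
$$Q^\flat(x_j)=g_S(t_j)=0\qquad\text{for all }j\in S.\tag{5.3}$$

The list $\mathcal L$ depends on neither the block nor $S$. Fix $Q\in\mathcal L$ with $Q^\flat\in W_1$. By Lemma 3.1 and (5.1), the probability of (5.3) is at most $2\delta_0+\delta_0^2/\delta_1\le3\delta_0$. A union bound over $\mathcal L$ gives $3\delta_1\le\varepsilon$.

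In total, Accept has probability at most $(3r+1)\varepsilon\le 4r\varepsilon$. ∎

## 6 The Boolean Verifier

It remains to encode the answers by Hadamard codes. The analysis follows the Fourier method of [Hås01, Kho01].

### 6.1 The Test

Let $V$ be a non-empty finite affine space over $\mathbb F_2$, with a fixed base point. A *table on $V$* has one Boolean variable for each affine function $V\to\mathbb F_2$ that vanishes at the base point. For such a function $\phi$, the literal of $\phi$ is its variable, and the literal of $\phi+1$ is the negation of that variable. The *encoding* of $a\in V$ gives the literal of each affine $\phi$ the value $\phi(a)$.

For an arbitrary assignment to the table, let $A(\phi)$ be $-1$ raised to the value of the literal of $\phi$. Fourier expansion gives, for all affine $\phi$,
$$A(\phi)=\sum_{a\in V}\hat A(a)(-1)^{\phi(a)},\qquad\sum_{a\in V}\hat A(a)^2=1.$$

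We create two separate tables $A,A'$ on $V(\mu_{r+1})$ for each question of the main prover. We create a table $B_i$ on $\mathbb F$ for each question of each point prover $i$. Let $\mathrm{Tr}\colon\mathbb F\to\mathbb F_2$ be the trace. A tuple of literals is sampled as follows.

1. Run the verifier of Section 5.2. This selects the tables $A,A',B_1,\dots,B_r$, and makes $y_0,\dots,y_r$ affine functions of $g\in V=V(\mu_{r+1})$.
2. Sample $\theta_0,\theta_1\in\mathbb F$ uniformly, and put $\psi_1(y)=\mathrm{Tr}(\theta_0+\theta_1y)$. Sample uniform $\mathbb F_2$-affine functions $\psi_2,\dots,\psi_r\colon\mathbb F\to\mathbb F_2$ and $\phi\colon V\to\mathbb F_2$.
3. Define the affine function
$$\Xi(g)=1+\mathrm{Tr}\big(\theta_0y_0(g)+\theta_1y_1(g)\big)+\sum_{i=2}^r\psi_i(y_i(g)).$$
4. For $i\le r$, let $\ell_i$ be the literal of $\psi_i$ in $B_i$. Let $\ell_{r+1}$ be the literal of $\phi$ in $A$, and let $\ell_{r+2}$ be the literal of $\phi+\Xi$ in $A'$.

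The $k=r+2$ literals lie in different tables, so their variables are distinct. The reduction lists one tuple for each outcome of the random choices. These outcomes are equally likely, and there are $N=\mathrm{poly}(n)$ of them.

### 6.2 Proof of Theorem 1.1

**Completeness.** Encode the strategy of Lemma 5.1, using the same answer in $A$ and $A'$. Since $y_i=a_i$ for all $i\ge2$,
$$\ell_2\oplus\dots\oplus\ell_k=1+\mathrm{Tr}(\theta_0y_0+\theta_1y_1).$$
On Accept the right hand side is $1+\ell_1$, which gives the first equation of the theorem. On Abstain it is $1$, which gives the second. Abstain has probability $\delta_1\le\varepsilon$.

**Soundness.** Fix an assignment and a non-empty $I\subseteq[k]$, and put $\beta_I=\mathbb E(-1)^{\sum_{i\in I}\ell_i}$.

If $I$ contains exactly one of $r+1$ and $r+2$, then replacing $\phi$ by $\phi+1$ flips the sign, so $\beta_I=0$. If $I$ contains neither, then $\beta_I=0$ because the $\psi_i$ are independent uniform affine functions.

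Suppose now that $I$ contains both. Averaging over $\phi$ gives
$$\mathbb E_\phi[A(\phi)A'(\phi+\Xi)]=\sum_g\hat A(g)\hat A'(g)(-1)^{\Xi(g)}.$$
For $i\ge2$ and $y\in\mathbb F$,
$$\mathbb E_{\psi_i}(-1)^{\psi_i(y)}=0,\qquad\mathbb E_{\psi_i}\big[B_i(\psi_i)(-1)^{\psi_i(y)}\big]=\hat B_i(y).$$
So $\beta_I=0$ unless $I=[k]$ or $I=[k]\setminus\{1\}$. For the first prover,
$$\mathbb E_{\theta_0,\theta_1}(-1)^{\mathrm{Tr}(\theta_0y_0+\theta_1y_1)}=\mathbf 1[y_0=y_1=0],$$
$$\mathbb E_{\theta_0,\theta_1}\big[B_1(\psi_1)(-1)^{\mathrm{Tr}(\theta_0y_0+\theta_1y_1)}\big]=\mathbf 1[y_0=1]\,\hat B_1(y_1).$$

In the two remaining cases we thus have $\beta_I=-\mathbb E\sum_g\hat A(g)\hat A'(g)X_I(g)$, where the expectation is over the verifier of the game and
$$X_{[k]}=\mathbf 1[y_0=1]\prod_{i=1}^r\hat B_i(y_i),\qquad X_{[k]\setminus\{1\}}=\mathbf 1[y_0=y_1=0]\prod_{i=2}^r\hat B_i(y_i).$$
By Cauchy–Schwarz and $\sum_g\hat A'(g)^2=1$,
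$$\beta_I^2\le\mathbb E\sum_g\hat A(g)^2X_I(g)^2.$$

Draw a strategy by choosing an answer to each question independently. The main prover answers $g$ with probability $\hat A(g)^2$, and point prover $i$ answers $y$ with probability $\hat B_i(y)^2$. The right hand side above is the expected probability of Accept when $I=[k]$, and of Abstain when $I=[k]\setminus\{1\}$. Lemma 5.3 therefore gives $|\beta_I|\le\sqrt{4r\varepsilon}$.

Finally, $\varepsilon\le2^{-(\log n)^{1-1/r}}$ and $N\le n^{O(1)}$. Since $r=k-2$, both $\varepsilon$ and $\sqrt{4r\varepsilon}$ are at most $2^{-c(\log N)^{1-1/(k-2)}}$ for a constant $c=c(k)>0$. ∎

## References

- [ABSSW25] P. Amireddy, A. R. Behera, S. Srinivasan, M. Sudan and S. V. Willumsgaard. Ideals, Macaulay bases, and PCPs. arXiv:2511.03703.
- [ALMSS98] S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM*, 1998.
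- [AS98] S. Arora and S. Safra. Probabilistic checking of proofs: a new characterization of NP. *J. ACM*, 1998.
- [BGLR93] M. Bellare, S. Goldwasser, C. Lund and A. Russell. Efficient probabilistically checkable proofs and applications to approximation. STOC 1993.
- [BS08] E. Ben-Sasson and M. Sudan. Short PCPs with polylog query complexity. *SIAM J. Comput.*, 2008.
- [DFKRS11] I. Dinur, E. Fischer, G. Kindler, R. Raz and S. Safra. PCP characterizations of NP: toward a polynomially-small error-probability. *Computational Complexity*, 2011.
- [DG13] I. Dinur and V. Guruswami. PCPs via the low-degree long code and hardness for constrained hypergraph coloring. ECCC TR13-122.
- [DHK15] I. Dinur, P. Harsha and G. Kindler. Polynomially low error PCPs with polyloglog n queries via modular composition. arXiv:1505.06362.
- [DKRS03] I. Dinur, G. Kindler, R. Raz and S. Safra. Approximating CVP to within almost-polynomial factors is NP-hard. *Combinatorica*, 2003.
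- [Hås01] J. Håstad. Some optimal inapproximability results. *J. ACM*, 2001.
- [HKLT19] P. Harsha, S. Khot, E. Lee and D. Thiruvenkatachari. Improved 3LIN hardness via linear label cover. APPROX/RANDOM 2019.
- [HKSS23] P. Harsha, M. Kumar, R. Saptharishi and M. Sudan. An improved line-point low-degree test. arXiv:2311.12752.
- [HV04] J. Håstad and S. Venkatesh. On the advantage over a random assignment. *Random Structures & Algorithms*, 2004.
- [Kho01] S. Khot. Improved inapproximability results for MaxClique, chromatic number and approximate graph coloring. FOCS 2001.
- [KP06] S. Khot and A. K. Ponnuswami. Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion. ICALP 2006.
- [MR10] D. Moshkovitz and R. Raz. Two-query PCP with subconstant error. *J. ACM*, 2010.
- [Ope26] OpenAI. Manuscript on polynomial-factor hardness of the closest vector and nearest codeword problems, 2026. Cited from memory for the idea in Section 3; no statement from it is assumed.
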